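\documentclass[a4paper,11pt,leqno]{article}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\tZ}{\widetilde{\mathbb Z}}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}

\title{\normalsize\textbf{ON THE ONSET OF CABLE-GRAPH LOOP PERCOLATION\\ IN DIMENSIONS 3 AND HIGHER}}
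\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study percolation of the loop soup on the cable graph of $\Z^d$, $d\geq3$, as a function of its intensity $\alpha$. The critical soup, $\alpha=\frac12$, is described by the Gaussian free field, but soups of nearby intensity are not. We prove that the percolation probability is of order $\alpha-\frac12$ as $\alpha\downarrow\frac12$. The critical exponent $\beta$ therefore equals $1$ in every dimension, including $d=3,4,5$, where the model is not of mean-field type. More generally, we determine the tail of the cluster capacity up to constants, in the critical window and above it. The proof builds a near-critical cluster out of generations of critical ones. It rests on a bound for the harmonic measure captured by a critical cluster, which holds uniformly behind arbitrary obstacles.
\end{abstract}

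\section{Introduction}\label{sec:intro}

The loop soup on the cable graph of $\Z^d$, $d\geq3$, percolates exactly when its intensity $\alpha$ exceeds $\frac12$. Absence of percolation at $\alpha=\frac12$ is due to Lupu \cite{Lup16}, and the converse to Chang, Du and Li \cite{CDL}. At $\alpha=\frac12$ the clusters are the sign clusters of the Gaussian free field. This has led to the law of their capacity \cite{DPR22}, to sharp one-arm estimates \cite{DW,DPR24,CD24,Gao2} and, for $d\leq5$, to their scaling limit \cite{CD26}.

This article asks how fast the infinite cluster grows once $\alpha$ has passed $\frac12$. The free field, and with it the exact formulas, are then lost. The argument of \cite{CDL} bounds the percolation probability from below by a multiple of $\alpha-\frac12$. Linear lower bounds of this kind hold for many models, and in low dimensions they are usually not expected to be sharp. Other results at intensities $\alpha\neq\frac12$, on cables or on the lattice, concern the location of thresholds or the behaviour at a fixed off-critical intensity, see for instance \cite{CS,BDKM,Gao1,Vog}. We know of no upper bound of matching order, in any dimension. We will show that the linear bound is sharp for all $d\geq3$.

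A related approach appears in the work of Rodriguez and Zhang \cite{RZ} on the free field in slabs. Building on \cite{DPR23,DPR24}, they treat all geometries between dimensions two and three by a single argument. Its basic observable is the capacity of the cluster, for a walk killed at rate $N^{-2}$, whose law does not depend on the geometry. The geometry enters only through potential theory: the energy is split into parts belonging to different ranges, and is estimated in the presence of rough obstacles. We too take the capacity as our observable, but study a change of intensity, which is not considered in \cite{RZ}.

\medskip

Let us state the results. The cable graph $\tZ^d$ is obtained from $\Z^d$ by replacing each edge with an interval of length one. Under $\P_\alpha$, we are given a Poisson process of loops on $\tZ^d$ with intensity $\alpha\mu$, where $\mu$ is the Brownian loop measure of \cite{Lup16}. An edge is \emph{open} if it is covered by the loops. Let $\cC\subset\Z^d$ be the set of vertices joined to $0$ by open edges, and
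\[
\theta(\alpha)=\P_\alpha(|\cC|=\infty).
\]

\begin{theorem}\label{thm:beta}
For all $d\geq3$ and $\alpha\in[\frac12,1]$,
\begin{equation}\label{eq:beta}
c\,(\alpha-\tfrac12)\leq\theta(\alpha)\leq C\,(\alpha-\tfrac12).
\end{equation}
\end{theorem}

The new part of \eqref{eq:beta} is the upper bound. Some comments are in order.

\begin{remark}
\begin{enumerate}[label={\arabic*)}]
\item For Bernoulli percolation, $\beta=1$ follows from the triangle condition \cite{BA}. Here the critical two-point function is of order $|x|^{2-d}$, so the triangle condition fails for $d\leq6$. Our proof is the same in all dimensions.
\item One can also leave the critical point by lowering the level of the free field. That perturbation is exactly solvable, and it too has exponent $1$ \cite{DPR23}. It enlarges the clusters of one sign at the expense of the others. Additional loops instead join clusters regardless of their sign, and they do so at all scales.
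\end{enumerate}
\end{remark}

Theorem~\ref{thm:beta} is the limit $\kappa\to\infty$ of the next result. We write $\capa(\cdot)$ for the random walk capacity, which is infinite on infinite sets.

\begin{theorem}\label{thm:tail}
Let $d\geq3$. There exists $c_1\in(0,\frac14)$ such that for all $\kappa\geq1$ and $\alpha\in[\frac12-c_1\kappa^{-1/2},1]$,
\begin{equation}\label{eq:tail}
\P_\alpha\big(\capa(\cC)\geq\kappa\big)\asymp\kappa^{-1/2}+(\alpha-\tfrac12)_+.
\end{equation}
\end{theorem}

The cluster thus keeps its critical tail up to capacities of order $|\alpha-\frac12|^{-2}$ on both sides of the transition. On the supercritical side it departs from that tail at exactly this order. In dimension three, comparing radius with capacity as in \cite{DPR23,RZ} turns this into a length scale. Let $B_R=[-R,R]^d\cap\Z^d$.

\begin{corollary}\label{cor:3d}
For $d=3$, $\alpha\in[\frac12,1]$ and $R\geq2$,
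\[
c\big(R^{-1/2}+\alpha-\tfrac12\big)\leq\P_\alpha(\cC\not\subset B_R)\leq C\big((R/\log R)^{-1/2}+\alpha-\tfrac12\big).
\]
\end{corollary}

The one-arm probability therefore crosses over from critical decay to the order of $\theta(\alpha)$ at the length $(\alpha-\frac12)^{-2}$, up to a logarithmic factor. In this sense the correlation length exponent equals $2$. This value agrees with the count of pivotal edges at criticality in \cite{CD25}.

\medskip

We turn to the ideas of the proof. A soup of intensity $\frac12+\eps$ is a critical soup together with an independent sprinkling of intensity $\eps$. We explore $\cC$ in generations. Each generation consists of the critical clusters that the sprinkled loops attach to the previous one. Expansions in generations of loops, and recursions for the capacity, are familiar at small intensity \cite{CS,Gao1}. Here the individuals are entire critical clusters, whose volume and capacity have infinite mean.

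We measure a generation by its \emph{flux}: the harmonic measure that it captures, for the walk killed at rate $N^{-2}$, when the earlier generations act as an obstacle. With $\kappa=N^{d-2}$, we show that each generation multiplies the expected flux, truncated at $\kappa$, by at most $C\eps\sqrt\kappa$. The main input is Theorem~\ref{thm:killed}. Roughly, it says that a critical cluster started at $x$ behind \emph{any} obstacle captures at most $C\sqrt\kappa$ times the flux of the single point $x$. This uniformity matters, because we know nothing about the shape of the earlier generations. The proof uses the exploration martingales of \cite{DW}, see also \cite{LW}, simultaneously for boxes at all scales below $N$. It needs no arm estimates.

The article is organised as follows. Section~\ref{sec:cap} is deterministic: it introduces the flux and decomposes the associated energy into scales. Section~\ref{sec:killed} proves the estimate for one critical cluster, and Section~\ref{sec:gen} the contraction from one generation to the next. The results above are deduced in Section~\ref{sec:bounds}. Appendix~\ref{app} collects elementary bounds on loops.

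Constants $c,C,\dots$ are positive and depend only on $d$, unless stated otherwise. Only numbered constants keep their value. We write $a\asymp b$ if $ca\leq b\leq Ca$.

\section{Capacity estimates behind an obstacle}\label{sec:cap}

Let $X$, with law $P_z$, be Brownian motion on $\tZ^d$, let $H_A$ be its entrance time in $A$, and let $\cE(f,f)=\int|\nabla f|^2$. Local times are normalised so that the trace of $X$ on $\Z^d$ has generator $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$. For $\lambda>0$, let $\tau_\lambda$ be the time at which the total local time on $\Z^d$ exceeds an independent exponential variable of rate $\lambda$. We write $g_A^\lambda$ for the Green's function of $X$ killed at $H_A\wedge\tau_\lambda$. It corresponds to the form $\cE(f,f)+\lambda\sum_{x\in\Z^d}f(x)^2$. We omit $\lambda$ when there is no such killing, and $A$ when it is empty. For finite $V\subset\Z^d$, $\capa(V)=\sum_{x\in V}\sum_{y\sim x}P_y(H_V=\infty)$.

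In Sections~\ref{sec:cap}--\ref{sec:gen} we fix an integer $J$, set
\begin{equation}\label{eq:scales}
N=2^J,\qquad\lambda=N^{-2},\qquad\kappa=N^{d-2},
\end{equation}
and assume that $\kappa>2d$. For finite $K,V\subset\Z^d$, let
\[
h_K(x)=P_x(\tau_\lambda<H_K),\qquad F_K(V)=\lambda\sum_{y\in\Z^d}P_y(H_V<H_K\wedge\tau_\lambda).
\]
We call $F_K(V)$ the \emph{flux} of $V$ behind the obstacle $K$. Both $F_K(V)$ and $F_K(V)\wedge\kappa$ are increasing and subadditive in $V$, and decreasing in $K$. By reversibility, the equilibrium measure of $K$ for the killed walk is
\begin{equation}\label{eq:equil}
e_K(x)=\lambda\sum_{y\in\Z^d}P_y(H_K<\tau_\lambda,\,X_{H_K}=x)=\lambda+\sum_{y\sim x}h_K(y),\qquad x\in K.
\end{equation}
It follows that, for $x\notin K$,
\begin{gather}
F_K(V)=e_{K\cup V}(V\setminus K)\geq\lambda|V\setminus K|,\qquad F_K(\{x\})=h_K(x)/g_K^\lambda(x,x)\asymp h_K(x),\label{eq:F1}\\
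\capa(V)\leq F_\emptyset(V),\qquad F_\emptyset(K\cup V)\leq F_\emptyset(K)+F_K(V).\label{eq:F2}
\end{gather}

The flux refers to the killed walk, whereas our loops are not killed. We therefore compare it with a massless energy. Fix $K$. The functions $v,v'$ below are defined on $\Z^d$, vanish on $K$, and are extended linearly to the edges. We write $\one$ for the indicator of $\Z^d\setminus K$, so extended, and $(\cdot,\cdot)$ for the pairing of a measure with a function. For a compact $A\subset\tZ^d\setminus K$ with finitely many components, let
\[
\Pi_Av(z)=E_z[v(X_{H_A});H_A<H_K],\qquad Q_A(v,v')=\cE(\Pi_Av,\Pi_Av'),\qquad Q_A(v)=Q_A(v,v).
\]
The function $\Pi_Av$ has minimal energy among functions that equal $v$ on $A$ and vanish on $K$ and at infinity. Moreover $\Pi_Av=g_Km_A^v$ for a signed measure $m_A^v$ with finite support in $A$, and $Q_A(v,v')=(m_A^v,v')$.

Call $v$ \emph{excessive} if $v\geq0$ and $\Delta v\leq0$ on $\Z^d\setminus K$. For example, $\one$ is excessive. For excessive $v$ one has $m_A^v\geq0$ and $\Pi_Av\leq v$. Hence
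\begin{equation}\label{eq:mono}
\text{if $v,v'$ are excessive, then $A\mapsto Q_A(v,v')$ is nonnegative and increasing.}
\end{equation}
Indeed, for $A\subset A'$ we have $(m_A^v,v')=(m_A^v,\Pi_{A'}v')=(m_{A'}^{v'},\Pi_Av)\leq(m_{A'}^{v'},v)$.

\begin{proposition}[Flux and energy]\label{prop:flux}
For disjoint finite sets $K,V\subset\Z^d$,
\[
F_K(V)\wedge\kappa\leq C\big(Q_V(h_K,\one)\wedge\kappa\big).
\]
In particular, $F_\emptyset(V)\wedge\kappa\asymp\capa(V)\wedge\kappa$.
\end{proposition}

\begin{proof}
We may assume that $q=Q_V(h_K,\one)\leq\kappa$. Let $f=\Pi_Vh_K$ and $p(y)=P_y(H_V<H_K\wedge\tau_\lambda)$. The function $p$ decays exponentially and vanishes on $K$, while $(\lambda-\Delta)h_K=\lambda$ off $K$. Also, $(\lambda-\Delta)p$ is supported on $V\cup K$, where $h_K=f$. Summation by parts gives
\[
F_K(V)=((\lambda-\Delta)h_K,p)=(f,(\lambda-\Delta)p)=q+\lambda(f,p)\leq q+\tfrac12F_K(V)+\lambda\big|\{y\in\Z^d:f(y)>\tfrac12\}\big|.
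\]
Since $h_K\leq\one$ is excessive, $\cE(f,f)=(m_V^{h_K},h_K)\leq q$. By the Sobolev inequality on $\Z^d$, the last term above is at most $C\lambda q^{d/(d-2)}$. This is at most $Cq$ because $\lambda\kappa^{2/(d-2)}=1$, which proves the first claim. If $K=\emptyset$ then $q=\capa(V)$, and the second claim follows with \eqref{eq:F2}.
\end{proof}

We now interpolate between $h_K$ and $\one$ by increasing the killing rate. For $0\leq j\leq J$, let
\[
\lambda_j=4^j\lambda,\qquad h_j(x)=P_x(\tau_{\lambda_j}<H_K),\qquad\rho_j=\lambda_j(1-h_j)1_{\Z^d\setminus K},
\]
so that $h_0=h_K$. For $j<J$ let $w_j=h_{j+1}-h_j$. Let $\cB_j$ be a partition of $\Z^d$ into a regular grid of boxes with side $r_j=(j+1)^22^{J-j}$, and put $v_B=g_K(\rho_j1_B)$ for $B\in\cB_j$. Since $\rho_j$ decays exponentially away from $K$, all series over $B$ below converge absolutely.

\begin{proposition}[Decomposition of the energy]\label{prop:decomp}
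The following hold for $0\leq j\leq J$ and $B\in\cB_j$.
\begin{enumerate}[label={(\roman*)}]
\item The functions $h_j$, $4^jh_0-h_j$, $v_B$ and $h_j-\sum_{B'\in\cB_j}v_{B'}$ are excessive, and $\one\leq(2d+1)h_J$.
\item $Q_A(v_B)\leq C\kappa2^{-3j/4}$ for all $A$.
\item If $j<J$, and $A$ is connected and contains a vertex, then
\begin{equation}\label{eq:decomp}
Q_A(w_j)\leq C\sum_{B\in\cB_j}Q_A(v_B)+C2^{-j}Q_A(h_0,\one).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Off $K$ we have $-\Delta h_j=\rho_j$ and $-\Delta(4^jh_0-h_j)=\lambda_j(h_j-h_0)\geq0$. The inequality $1-e^{-4^js}\leq4^j(1-e^{-s})$ gives $h_j\leq4^jh_0$. By the Riesz decomposition, $h_j-g_K\rho_j$ is nonnegative and harmonic off $K$. Finally $\lambda_J=1$, so at this rate the walk is killed before its first jump with probability $1/(2d+1)$. This proves (i).

For (ii), we use $\rho_j\leq\lambda_j$ and $d\geq3$ to get
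\[
Q_A(v_B)\leq\cE(v_B,v_B)\leq\lambda_j^2\sum_{y,y'\in B}g(y,y')\leq C\lambda_j^2r_j^{d+2}=C(j+1)^{2d+4}2^{-j(d-2)}\kappa\leq C\kappa2^{-3j/4}.
\]

For (iii), write $\lambda'=\lambda_{j+1}$. Off $K$ one has $(\lambda'-\Delta)w_j=3\rho_j$, so $w_j=3g_K^{\lambda'}\rho_j$. Let $k=g_K^{\lambda'}-g_{K\cup A}^{\lambda'}$. The function $3k\rho_j$ equals $w_j$ on $A$ and vanishes on $K$ and at infinity. Its energy, including the killing term, is $9(\rho_j,k\rho_j)$. Hence
\[
Q_A(w_j)\leq9\sum_{y,y'\in\Z^d}\rho_j(y)k(y,y')\rho_j(y').
\]
Here $k(y,y')$ is the mass of the paths from $y$ to $y'$ that survive the killing, avoid $K$ and visit $A$. In particular $k\leq g_K-g_{K\cup A}$. The pairs with $|y-y'|_\infty\leq r_j$ lie in equal or neighbouring boxes $B,B'$. Each such pair of boxes contributes at most $Q_A(v_B,v_{B'})\leq\frac12(Q_A(v_B)+Q_A(v_{B'}))$ to the sum. This gives the first term in \eqref{eq:decomp}.

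If $|y-y'|_\infty>r_j$, then either the path or its reversal has diameter at least $r_j/2$ after its first visit to $A$. From any starting point, $X$ covers this diameter before $\tau_{\lambda'}$ with probability at most $Ce^{-cr_j\sqrt{\lambda'}}\leq Ce^{-c(j+1)^2}$. By reversibility, the bound $\rho_j(y')\leq\lambda'$ and the Markov property at $H_A$, these pairs contribute at most
\[
Ce^{-c(j+1)^2}\sum_y\rho_j(y)P_y(H_A<H_K).
\]
If $A$ meets an edge with one endpoint in $K$, then by our assumption on $A$ it contains the other endpoint. Thus $P_y(H_A<H_K)=\Pi_A\one(y)$ for all vertices $y$. The last sum therefore equals $Q_A(g_K\rho_j,\one)$, which is at most $4^jQ_A(h_0,\one)$ by (i) and \eqref{eq:mono}. This gives the second term in \eqref{eq:decomp}.
\end{proof}

\section{Killed estimates for a critical cluster}\label{sec:killed}

In this section we bound the flux of one critical cluster. We first recall the standard facts on loop soups that we use, see \cite{LeJ,Lup16,Lup18}. Below, $A\subset\tZ^d$ is closed and $z,z'\notin A$. We write $\nu_z$ for the It\^o measure of the excursions of $X$ from $z$ back to $z$.

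\begin{enumerate}[label={(L\arabic*)}]
\item\label{L1} The set covered by a soup is a.s.\ open and contains $\Z^d$. Its components are the \emph{clusters}. The loops avoiding $A$ form the soup of the motion killed on $A$, independently of the other loops. The same holds conditionally when $A$ is a stopping set, by the strong Markov property of Poisson processes \cite{Roz}.
\item\label{L2} In a soup of intensity $\vartheta>0$, the total local time at $z$ of the loops avoiding $A$ is Gamma distributed, with shape $\vartheta$ and scale $g_A(z,z)$. Given that it equals $t$, the excursions of these loops from $z$ form a Poisson process with intensity $t\nu_z$, restricted to excursions avoiding $A$. Moreover, $\mu(\gamma\ni z,\,\gamma\cap A\neq\emptyset)=\log(g(z,z)/g_A(z,z))$.
\item\label{L3} At intensity $\frac12$, all clusters are bounded. The loops avoiding $A$ can be coupled with a free field $\varphi$ of covariance $g_A$, so that their local time is $\varphi^2/2$ and their clusters are the components of $\{\varphi\neq0\}$. They connect $z$ and $z'$ with probability $\frac2\pi\arcsin\big(g_A(z,z')/\sqrt{g_A(z,z)g_A(z',z')}\big)$.
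\end{enumerate}

Let $K\subset\Z^d$ be finite, $x\in\Z^d\setminus K$ and $t>0$. Take a Poisson process with intensity $t\nu_x$ of excursions avoiding $K$, and an independent soup of intensity $\frac12$ of loops avoiding $K\cup\{x\}$. Let $\cC_x^t$ be the vertex set of the cluster of $x$ in their union, and put
\[
\Psi_K(x,t)=\E\big[F_K(\cC_x^t)\wedge\kappa\big].
\]

\begin{theorem}\label{thm:killed}
For all finite $K\subset\Z^d$, $x\in\Z^d\setminus K$ and $t>0$,
\begin{equation}\label{eq:killed}
\Psi_K(x,t)\leq C\,h_K(x)\big(1+\sqrt{\kappa t}+t\big).
\end{equation}
\end{theorem}

We begin with a reduction. If the excursions are split into two families, then the cluster of $x$ is the union of the two corresponding clusters. So $\Psi_K(x,\cdot)$ is increasing and subadditive, and it suffices to prove \eqref{eq:killed} for almost every $t\leq\kappa/2$. By \ref{L2} and \ref{L3}, we may then take $\cC_x^t$ to be the vertex set of the sign cluster of $x$ for the field $\varphi$ with covariance $g_K$, conditioned on $\varphi_x=\sqrt{2t}\leq\sqrt\kappa$.

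Explore this cluster, starting from $A_0=\{x\}$. Repeatedly choose, by a fixed rule, an edge not yet examined that has an explored endpoint. Move along it at unit speed until $\varphi$ vanishes or the other endpoint is reached. Let $A_u$ be the set explored by time $u$, and $(\cF_u)$ the filtration of the exploration. The set $A_u$ is connected, it a.s.\ avoids $K$, and $\varphi\geq0$ on it. The exploration ends after a finite time, when the vertex set of $A_u$ is $\cC_x^t$. Set
\[
M^v(u)=\kappa^{-1/2}(m_{A_u}^v,\varphi),\qquad q_u=\kappa^{-1}Q_{A_u}.
\]
The processes $M^v$ are continuous martingales, with
\begin{equation}\label{eq:bracket}
\langle M^v,M^{v'}\rangle_u=q_u(v,v')-q_0(v,v').
\end{equation}
To see this, suppose first that $v=g_K\rho$ and $v'=g_K\rho'$, with $\rho,\rho'$ finitely supported in $\Z^d$. By the strong Markov property of $\varphi$, we have $\sqrt\kappa M^v(u)=\E[(\rho,\varphi)\mid\cF_u]$, and the conditional covariance of $(\rho,\varphi)$ and $(\rho',\varphi)$ is $(\rho,g_K\rho')-Q_{A_u}(v,v')$. Both are continuous in $u$, because $\varphi$ and the hitting distributions of $A_u$ are. This is the exploration martingale of \cite{DW}. The general case follows, since up to any given time only finitely many values of $v$ and $v'$ matter.

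We abbreviate $S_j=M^{h_j}$, $W_j=M^{w_j}=S_{j+1}-S_j$, $M_B=M^{v_B}$ and $s=S_0(0)$. Since $g_K(x,x)\geq1/(2d)$,
\begin{equation}\label{eq:initial}
s\leq2d\,h_K(x)\sqrt{2t/\kappa},\qquad S_j(0)\leq2d,\qquad q_0(v,v')\leq2d\,v(x)v'(x)/\kappa\quad\text{for }v,v'\geq0.
\end{equation}
By \eqref{eq:mono} and \eqref{eq:bracket}, the martingales of excessive functions are nonnegative and have increasing mutual brackets. Proposition~\ref{prop:decomp}(i) thus yields
\begin{equation}\label{eq:order}
0\leq\sum_{B\in\cB_j}M_B\leq S_j\leq4^jS_0,\qquad\sum_{B,B'\in\cB_j}d\langle M_B,M_{B'}\rangle\leq d\langle S_j\rangle\leq16^jd\langle S_0\rangle,
\end{equation}
where all summands are nonnegative. Let $T$ be the first time at which $q_u(h_0,\one)=1$ or the exploration ends. For $u\leq T$ we have $q_u(h_0)\leq q_u(h_0,\one)\leq1$.

The following lemma is the heart of the matter. It says that the martingale at the lattice scale is no more likely to become large than the one at scale $N$, although \eqref{eq:order} only compares them up to a factor $N^2$.

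\begin{lemma}\label{lem:scales}
There exists $b=b(d)>2d$ such that $\P\big(\sup_{u\leq T}S_J(u)\geq b\big)\leq Cs$.
\end{lemma}

\begin{proof}
Let $b>2d$, to be fixed at the end. Constants in this proof do not depend on $b$. For $j\leq J$, define
\begin{align*}
T_j&=T\wedge\inf\{u:S_j(u)\geq b\text{ or }q_u(h_j)\geq b^2\},\\
\sigma_j&=T_j\wedge\inf\{u:S_0(u)\geq8^{-j}\text{ or }\langle S_0\rangle_u\geq64^{-j}\}.
\end{align*}
A nonnegative continuous martingale started at $s$ is a time-changed Brownian motion stopped at or before its first zero. So it reaches a level $y$ with probability at most $s/y$, and its bracket reaches $y^2$ with probability at most $s/y$. Hence
\begin{equation}\label{eq:sigma}
\P(\sigma_j<T_j)\leq2\cdot8^js.
\end{equation}
Fix $j<J$, and let $B$ range over $\cB_j$. Little happens at scale $j$ before time $\sigma_j$: by \eqref{eq:initial}, \eqref{eq:order} and $\kappa\geq2^J$,
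\begin{equation}\label{eq:early}
\sum_Bq_{\sigma_j}(v_B)\leq2d/\kappa+4^{-j}\leq C2^{-j},\qquad\sup_{u\leq\sigma_j}|W_j(u)-W_j(0)|\leq8\cdot2^{-j}.
\end{equation}
The second bound is trivial if $\sigma_j=0$, and otherwise follows from $|W_j|\leq4^{j+1}S_0$.

On $[\sigma_j,T_j]$ we exclude three events, none of which occurs if $\sigma_j=T_j$. We bound their probabilities conditionally on $\cF_{\sigma_j}$. We use the exponential inequality $\P(\sup|M|\geq y,\,\langle M\rangle_\infty\leq a)\leq2e^{-y^2/2a}$ for continuous martingales started at $0$. Let $Y_B(u)=M_B(u\wedge T_j)-M_B(u\wedge\sigma_j)$.

\emph{The first event} is that $\sup|Y_B|\geq2^{-j/4}$ for some $B$. By Doob's inequality, $|Y_B|$ reaches half of this level with probability at most $4\cdot2^{j/2}\,\E[\langle Y_B\rangle_\infty\mid\cF_{\sigma_j}]$. By Proposition~\ref{prop:decomp}(ii), $\langle Y_B\rangle_\infty\leq C2^{-3j/4}$, so it then covers the other half with probability at most $2\exp(-c2^{j/4})$. By \eqref{eq:order}, $\sum_B\langle Y_B\rangle_\infty\leq\langle S_j\rangle_{T_j}\leq b^2$. The first event thus has probability at most $8b^22^{j/2}\exp(-c2^{j/4})$.

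\emph{The second event} is that $\sup|Z|\geq b2^{-j/8}$, where
\[
Z=\sum_B\int Y_B1_{\{|Y_B|\leq2^{-j/4}\}}\,dY_B.
\]
By \eqref{eq:order}, $\langle Z\rangle_\infty\leq2^{-j/2}b^2$, so this event has probability at most $2\exp(-2^{j/4}/2)$. Suppose that neither event occurs. Since each $M_B$ is nonnegative, $\sum_B|Y_B(T_j)|\leq S_j(T_j)+S_j(\sigma_j)\leq2b$. It\^o's formula gives
\[
\sum_B\langle Y_B\rangle_{T_j}=\sum_BY_B(T_j)^2-2Z(T_j)\leq2b2^{-j/4}+2b2^{-j/8}.
\]
Together with \eqref{eq:early} and \eqref{eq:decomp}, this shows that
\begin{equation}\label{eq:wj}
q_{T_j}(w_j)\leq C_1b2^{-j/8}.
\end{equation}

\emph{The third event} is that \eqref{eq:wj} holds and yet $|W_j(u)-W_j(\sigma_j)|\geq\sqrt{C_1b}\,2^{-j/32}$ for some $u\in[\sigma_j,T_j]$. Its probability is at most $2\exp(-2^{j/16}/2)$.

We multiply the three bounds by \eqref{eq:sigma} and sum over $j$. Outside an event of probability at most $Cb^2s$, we then have $\sup S_0\leq1$ and, for all $j<J$,
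\[
q_{T_j}(w_j)^{1/2}+\sup_{u\leq T_j}|W_j(u)-W_j(0)|\leq C\sqrt b\,2^{-j/32}.
\]
Assume this, let $j\leq J$, and suppose that $T_i=T$ for all $i<j$. Since $h_j=h_0+\sum_{i<j}w_i$, the triangle inequality gives, for all $u\leq T$,
\[
q_u(h_j)^{1/2}\leq1+C_2\sqrt b,\qquad S_j(u)\leq S_j(0)+S_0(u)+C_2\sqrt b\leq2d+1+C_2\sqrt b.
\]
Fix $b$ with $2d+1+C_2\sqrt b<b$. Then $T_j=T$. By induction the last display holds for $j=J$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:killed}]
Let $T'=T\wedge\inf\{u:S_J(u)\geq b\}$. Stopped at $T'$, both $S_0$ and $S_J$ are bounded in $L^2$, so
\[
\E\big[\langle S_0,S_J\rangle_{T'}\big]\leq\E[S_0(T')S_J(T')]\leq b\,\E[S_0(T')]=bs.
\]
As $\one\leq(2d+1)h_J$ and $m_{A}^{h_0}\geq0$, we have $q_{T'}(h_0,\one)\leq(2d+1)q_{T'}(h_0,h_J)$. By \eqref{eq:bracket}, \eqref{eq:initial} and Lemma~\ref{lem:scales},
\[
\E[q_T(h_0,\one)]\leq\E[q_{T'}(h_0,\one)]+\P(T'<T)\leq C\big(h_K(x)/\kappa+s\big).
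\]
By Proposition~\ref{prop:flux} and \eqref{eq:mono}, $F_K(\cC_x^t)\wedge\kappa\leq C\kappa\,q_T(h_0,\one)$. The bound on $s$ in \eqref{eq:initial} now gives \eqref{eq:killed}.
\end{proof}

\section{Sprinkling estimates}\label{sec:gen}

We now change the intensity. Let $\alpha_0\in[\frac14,\frac12]$ and $\eps\in(0,\frac14]$. Let $\cL$ and $\cL'$ be independent soups with intensities $\alpha_0$ and $\eps$. Open edges and the set $\cC$ refer to $\cL\cup\cL'$.

We define closed sets $D_n\subset K_n$ of $\tZ^d$, and write $V_n=K_n\cap\Z^d$. Let $D_0=\emptyset$, and let $K_0$ be the closure of the $\cL$-cluster of $0$. Given $K_n$:
\begin{itemize}
\item $D_{n+1}$ is the closure of the union of all segments that start at a vertex of $V_n$, lie in one edge, and are covered by $\cL\cup\cL'$;
\item $K_{n+1}$ is the closure of the union of $K_n$, $D_{n+1}$, the loops of $\cL'$ meeting $D_{n+1}$, and all $\cL$-clusters meeting any of these.
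\end{itemize}
The sets $K_n$ are connected. They are a.s.\ bounded, because $\cL$-clusters are bounded and only finitely many loops of diameter at least one meet a bounded set. Every vertex joined to $V_n$ by an open edge lies in $V_{n+1}$, so $\cC\subset\bigcup_nV_n$. Since $\cL$-clusters are open, those meeting $K_n$ are contained in it, and $\cL$ covers no boundary point of $K_n$.

In this section, $\cF_n$ is generated by the loops of $\cL$ meeting $K_n$ and the loops of $\cL'$ meeting $D_n$. All these loops lie in $K_n$. They determine the first $n$ steps, which are unaffected by adding or removing other loops. Hence \ref{L1} applies: given $\cF_n$, the loops of $\cL$ avoiding $K_n$ and the loops of $\cL'$ avoiding $D_n$ are independent soups. We call these loops \emph{unexplored}.

With $V_{-1}=\emptyset$, the $n$-th generation and its flux are
\[
U_n=V_n\setminus V_{n-1},\qquad f_n=F_{V_{n-1}}(V_n)=e_{V_n}(U_n).
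\]
Let $G_n\in\cF_n$ be the event that $f_n<\kappa$ and that every vertex outside $K_n$ is at distance at least $e^{-\sqrt\kappa}$ from $K_n$.

\begin{theorem}\label{thm:contraction}
For all $n\geq0$, on the event $G_n$,
\[
\E[f_{n+1}\wedge\kappa\mid\cF_n]\leq C_3\,\eps\sqrt\kappa\,f_n.
\]
\end{theorem}

New vertices are reached in two ways, which we treat separately. For a loop $\gamma$, let $\cC(\gamma)$ consist of the vertices of $\gamma$ and of the unexplored $\cL$-clusters meeting $\gamma$. Let $\Gamma$ be the set of loops that visit at least two vertices, meet $U_n$ and avoid $V_{n-1}$. For a vertex $y\notin V_n$, let $\cL'_y$ be the set of unexplored loops of $\cL'$ that visit $y$ and avoid $V_n$. Let $\cC(y)$ be the vertex set of the cluster of $y$ formed by $\cL'_y$ and the unexplored loops of $\cL$.

\begin{lemma}[Loops]\label{lem:loops}
On $G_n$, we have $\int_\Gamma\E[F_{V_n}(\cC(\gamma))\wedge\kappa\mid\cF_n]\,\mu(d\gamma)\leq C\sqrt\kappa\,f_n$.
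\end{lemma}

\begin{lemma}[Edges]\label{lem:edges}
On $G_n$, if $I$ is an edge with endpoints $x\in U_n$ and $y\notin V_n$, then
\[
\E\big[1_{\{I\text{ open}\}}\,(F_{V_n}(\cC(y))\wedge\kappa)\mid\cF_n\big]\leq C\eps\sqrt\kappa\,h_{V_n}(y).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
We claim that
\begin{equation}\label{eq:cover}
U_{n+1}\subset\bigcup_{\gamma\in\cL'\cap\Gamma\text{ unexplored}}\cC(\gamma)\ \cup\bigcup_{\substack{x\in U_n,\ y\notin V_n\\ \{x,y\}\text{ open}}}\cC(y).
\end{equation}
Let $z\in U_{n+1}$. Its $\cL$-cluster avoids $K_n$. It meets either $D_{n+1}$, or an unexplored loop $\gamma\in\cL'$ that meets $D_{n+1}$. Note that $D_{n+1}\setminus D_n$ lies on segments starting from $U_n$.

In the first case, the cluster meets such a segment in an edge $\{x,y\}$ with $x\in U_n$. As it contains a vertex and avoids $x$, it covers the rest of this edge. So the edge is open, $y\notin V_n$ and $z\in\cC(y)$.

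In the second case, if $\gamma$ visits no vertex outside $V_n$, then $\gamma\subset D_{n+1}$ and we are back in the first case. If $\gamma$ visits vertices both in and outside $V_n$, then $\gamma\in\Gamma$, because $V_{n-1}\subset D_n$, and $z\in\cC(\gamma)$. Otherwise $\gamma$ avoids $V_n$ and reaches a segment starting at some $x\in U_n$ through the other endpoint $y$ of its edge. Then $\{x,y\}$ is open, $\gamma\in\cL'_y$ and $z\in\cC(y)$. This proves \eqref{eq:cover}.

Now apply the subadditivity of $F_{V_n}(\cdot)\wedge\kappa$ to \eqref{eq:cover}. By Campbell's formula and Lemma~\ref{lem:loops}, the first union contributes at most $C\eps\sqrt\kappa f_n$. So does the second, by Lemma~\ref{lem:edges}, since \eqref{eq:equil} gives $\sum_{x\in U_n}\sum_{y\sim x}h_{V_n}(y)\leq f_n$.
\end{proof}

\subsection{Loops}

A long loop is rare, and we exploit this by placing it in a soup of large intensity. The square root in \eqref{eq:killed} then produces a gain that is summable over scales.

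\begin{proof}[Proof of Lemma~\ref{lem:loops}]
Denote the integrand by $\psi(\gamma)$. The \emph{size} of a loop is the $\ell^\infty$-diameter of its vertex set. We first show that for $x\in U_n$, $K\subset V_n\setminus\{x\}$ and $1\leq\vartheta\leq\kappa$,
\begin{equation}\label{eq:rooted}
\int_{\Gamma'}\psi\,d\mu\leq C\sqrt{\kappa/\vartheta}\;F_K(\{x\}),
\end{equation}
where $\Gamma'$ is the set of loops of size at least $\vartheta$ that visit $x$ and avoid $K$.

Take an auxiliary soup of intensity $\vartheta$ of loops visiting $x$ and avoiding $K$, and let $t$ be its local time at $x$. By Lemma~\ref{lem:app}(i), $\vartheta\mu(\Gamma')\leq C$. So this soup contains a loop of $\Gamma'$ with probability at least $c\vartheta\mu(\Gamma')$. On that event, a uniformly chosen such loop has law $\mu(\,\cdot\mid\Gamma')$. The unexplored loops of $\cL$ are dominated by a soup of intensity $\frac12$ avoiding $K\cup\{x\}$, and $F_{V_n}\leq F_K$. By \ref{L2}, Theorem~\ref{thm:killed} and $\E[t]\leq C\vartheta$, we obtain
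\[
c\vartheta\int_{\Gamma'}\psi\,d\mu\leq\E[\Psi_K(x,t)]\leq Ch_K(x)\big(1+\sqrt{\kappa\vartheta}+\vartheta\big)\leq Ch_K(x)\sqrt{\kappa\vartheta}.
\]
In view of \eqref{eq:F1}, this is \eqref{eq:rooted}.

Next we choose the roots. Let $B\subset\Z^d$, $m=|U_n\cap B|$ and $K'=V_n\setminus(U_n\cap B)$. Start from $U^m=U_n\cap B$. For $i=m,\dots,1$, let $x_i$ minimise $e_{K'\cup U^i}$ over $U^i$, and put $U^{i-1}=U^i\setminus\{x_i\}$. Then
\[
F_{K'\cup U^{i-1}}(\{x_i\})=e_{K'\cup U^i}(x_i)\leq\frac{F_{K'}(U^i)}{i}\leq\frac{F_{K'}(U^m)}{i}=\frac{e_{V_n}(U_n\cap B)}{i}.
\]
A loop of $\Gamma$ with all its vertices in $B$ avoids $K'$. If $i$ is the least index such that it visits $x_i$, it also avoids $U^{i-1}$. Summing \eqref{eq:rooted} over $i$, we find that the loops of $\Gamma$ with vertices in $B$ and size at least $\vartheta$ contribute at most
\begin{equation}\label{eq:box}
C\sqrt{\kappa/\vartheta}\,\log(2+m)\,e_{V_n}(U_n\cap B).
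\end{equation}

Let $1\leq2^k<\kappa$. A loop with size in $[2^k,2^{k+1})$ has its vertices in one of the boxes $2^{k+1}z+[0,2^{k+2})^d$, $z\in\Z^d$, and each vertex lies in $2^d$ of them. By \eqref{eq:box} with $\vartheta=2^k$, these loops contribute at most $C\sqrt\kappa\,2^{-k/2}(k+1)f_n$, which is summable in $k$. For loops of size at least $\kappa$ we take $B=\Z^d$ and $\vartheta=\kappa$. On $G_n$, \eqref{eq:F1} gives $|U_n|\leq\kappa/\lambda\leq\kappa^3$, so these loops contribute at most $Cf_n\log\kappa$.
\end{proof}

\subsection{Edges}

An edge left closed by $\cL$ can also be opened by many small loops acting together. This is a one-dimensional covering problem.

\begin{proof}[Proof of Lemma~\ref{lem:edges}]
All expectations in this proof are conditional on $\cF_n$. We have $K_n\cap I=[x,p]$ for some point $p$, at distance $r\in[e^{-\sqrt\kappa},1]$ from $y$. Let $t$ and $t'$ be the local times at $y$ of $\cL$ and of $\cL'_y$. By \ref{L2} and $g_{K_n}(y,y)\leq r$,
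\begin{equation}\label{eq:moments}
\E[t^2]\leq Cr^2,\qquad\E\big[\sqrt{t'}+t'\big]\leq C\eps.
\end{equation}

Condition further on $t$ and $t'$, on the excursions of $\cL$ and $\cL'_y$ from $y$ that start along $I$, on all loops contained in the interior of $I$, and on the loops of $\cL'$ meeting $V_n$. This determines whether $I$ is open. The excursions starting along $I$ stay in $I$, as they avoid $x$. So $\cC(y)$ is determined by the other excursions from $y$ and by the remaining unexplored loops of $\cL$. By \ref{L2}, these are dominated by the configuration that defines $\Psi_{V_n}(y,t+t')$. In view of Theorem~\ref{thm:killed} and \eqref{eq:moments}, it remains to show that
\begin{equation}\label{eq:edgegoal}
\E\big[1_{\{I\text{ open}\}}(1+\sqrt{\kappa t}+t)\big]\leq C\eps\sqrt\kappa.
\end{equation}

For this, condition instead on the loops in the $\cL$-cluster of $y$, which determine $t$. This cluster meets $I$ in a segment $(p',y]$. Let $\delta$ be the length of the gap $(p,p')$. Every loop of $\cL$ meeting the gap is contained in it. By \ref{L1}, the loops of $\cL\cup\cL'$ contained in the gap form a soup of intensity $\alpha_0+\eps\leq\frac34$ on this interval.

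The other loops meeting the gap are unexplored loops of $\cL'$, independent of that soup. They cover segments attached to $p$ or $p'$. Let $\eta\in[0,\delta]$ be the supremum of the lengths of these segments. By Lemma~\ref{lem:app}(ii), $\eta>a$ has probability at most $C\eps\log(2/a)$. If $I$ is open, the soup inside the gap covers all its points at distance more than $\eta$ from $p$ and $p'$. By Lemma~\ref{lem:app}(iii), the conditional probability that $I$ is open is therefore at most
\[
C\int_0^1\eps\log\big(2/(\delta a^4)\big)\,da\leq C\eps\log(2/\delta).
\]

Finally we bound $\delta$ from below. Let $a\in(0,\frac12]$, and let $z\in[p,y]$ be at distance $ar$ from $p$. If $\delta<ar$, then $\cL$ connects $z$ to $y$. We have $g_{K_n}(z,y)=a\,g_{K_n}(y,y)$ and $g_{K_n}(z,z)\geq ra(1-a)$. By \ref{L3} and $\alpha_0\leq\frac12$, it follows that $\P(\delta<ar)\leq\sqrt{2a}$. Hence $\E[\log^2(2/\delta)]\leq C\log^2(2/r)$. By Cauchy--Schwarz and \eqref{eq:moments}, the left side of \eqref{eq:edgegoal} is at most
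\[
C\eps\log(2/r)\big(1+\sqrt{\kappa r}\big)\leq C\eps\sqrt\kappa,
\]
because $r\geq e^{-\sqrt\kappa}$ and $\sqrt r\log(2/r)\leq C$.
\end{proof}

\section{Upper and lower bounds}\label{sec:bounds}

We now sum over the generations. The results of the introduction will follow from the next statement.

\begin{proposition}\label{prop:window}
There exists $c_2\in(0,\frac14)$ such that for all $\kappa\geq1$ and $|\alpha-\frac12|\leq c_2\kappa^{-1/2}$,
\[
\E_\alpha[\capa(\cC)\wedge\kappa]\asymp\sqrt\kappa.
\]
\end{proposition}

\begin{proof}
At $\alpha=\frac12$, by \ref{L3} and \cite[Theorem 3.7]{DPR22}, the cluster of $0$ in $\tZ^d$ has capacity larger than $\kappa$ with probability $\frac2\pi\arctan\big((g(0,0)\kappa-1)^{-1/2}\big)$, for $\kappa>1/g(0,0)$. This capacity lies between $\capa(\cC)$ and $(2d+1)\capa(\cC)$, by subadditivity and translation invariance. The claim follows for $\alpha=\frac12$.

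For other $\alpha$, we may increase $\kappa$ by a bounded factor. So we assume that $\kappa$ is as in \eqref{eq:scales} and exceeds a large constant. Let $\Phi(\alpha)=\E_\alpha[F_\emptyset(\cC)\wedge\kappa]$, where $F_\emptyset=\infty$ on infinite sets. By Proposition~\ref{prop:flux}, $\Phi(\alpha)\asymp\E_\alpha[\capa(\cC)\wedge\kappa]$. We will show, in the setting of Section~\ref{sec:gen}, that
\begin{equation}\label{eq:stable}
\Phi(\alpha_0+\eps)\leq2\Phi(\alpha_0)+C\qquad\text{if }C_3\eps\sqrt\kappa\leq\tfrac12.
\end{equation}
Since $\Phi$ is increasing, the proposition follows on taking $\alpha_0=\frac12$ and $\alpha_0=\frac12-\eps$.

Let $\zeta$ be the first $n$ such that $f_0+\dots+f_n\geq\kappa$ or $G_n$ fails. Put $a_n=\E[(f_n\wedge\kappa)1_{\{\zeta\geq n\}}]$, so that $a_0=\Phi(\alpha_0)$. The event $\{\zeta\geq n+1\}$ belongs to $\cF_n$ and implies $G_n$. Theorem~\ref{thm:contraction} therefore gives $a_{n+1}\leq a_n/2$, whence
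\[
\E\Big[\sum_{n\leq\zeta}f_n\wedge\kappa\Big]\leq2\Phi(\alpha_0).
\]
If $\zeta=\infty$, the sum is at least $F_\emptyset(\cC)$, by \eqref{eq:F2}. If $\zeta<\infty$ and $f_0+\dots+f_\zeta\geq\kappa$, the sum is at least $\kappa$.

In the remaining case, $|V_\zeta|\leq\kappa^3$ by \eqref{eq:F1}, and some vertex outside $K_\zeta$ is within distance $e^{-\sqrt\kappa}$ of the boundary of $K_\zeta$. Since $K_\zeta$ is connected, a vertex of $B_{\kappa^3}$ is then within that distance of a point not covered by $\cL$. By Lemma~\ref{lem:app}(iv), this has probability at most $C\kappa^{3d}e^{-\sqrt\kappa/8}\leq C/\kappa$. This proves \eqref{eq:stable}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:beta} and~\ref{thm:tail}]
By monotonicity we may assume that $\eps=\alpha-\frac12\geq0$. Let $\kappa'=\kappa\wedge(c_2/\eps)^2$. If $\kappa'<1$ there is nothing to prove. Otherwise, by Markov's inequality and Proposition~\ref{prop:window},
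\[
\theta(\alpha)\leq\P_\alpha(\capa(\cC)\geq\kappa)\leq\frac{\E_\alpha[\capa(\cC)\wedge\kappa']}{\kappa'}\leq C\big(\kappa^{-1/2}+\eps\big).
\]
Letting $\kappa\to\infty$ gives the upper bound in \eqref{eq:beta}.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:beta} and~\ref{thm:tail}]
The lower bound in \eqref{eq:beta} comes from \cite[Section 3]{CDL}, as follows. Add to the critical soup each pair of adjacent edges, independently with probability $p$. Let $\pi_n(p)$ be the probability that $0$ is then connected to graph distance $n$. It is shown there that the right derivative of $\pi_n$ is at least $c(1-C\pi_n(p))$, for $n\geq3$ and $0\leq p<\frac12$. Thus $\pi_n(p)\geq cp$, uniformly in $n$. The loops that visit exactly the three vertices of a given pair cover that pair and have $\mu$-mass at least $c$. These classes of loops are disjoint. So a soup of intensity $\eps\leq\frac12$ dominates the added pairs with $p=c\eps$, and $\theta(\frac12+\eps)\geq c\eps$.

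It remains to bound the left side of \eqref{eq:tail} from below by $c\kappa^{-1/2}$. For $L>1$ and $\alpha=\frac12-c_2(L\kappa)^{-1/2}$, Proposition~\ref{prop:window} gives
\[
L\kappa\,\P_\alpha(\capa(\cC)\geq\kappa)\geq\E_\alpha[\capa(\cC)\wedge L\kappa]-\E_\alpha[\capa(\cC)\wedge\kappa]\geq(c\sqrt L-C)\sqrt\kappa.
\]
Fix $L$ large and set $c_1=c_2/\sqrt L$. Larger values of $\alpha$ are covered by monotonicity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:3d}]
If $\cC\subset B_R$, then $\capa(\cC)\leq CR$. Otherwise $\cC$ contains vertices $x_i$ with $|x_i|_\infty=i$, for $1\leq i\leq R$. The uniform probability measure on them has Green energy at most $C(\log R)/R$, so $\capa(\cC)\geq cR/\log R$. Both bounds now follow from Theorem~\ref{thm:tail}.
\end{proof}

We end with what the argument leaves open.

\begin{remark}
\begin{enumerate}[label={\arabic*)}]
\item (Radius). We expect that $\P_\alpha(\cC\not\subset B_R)\asymp R^{-(d-2)/2}+\alpha-\frac12$ for $\alpha\in[\frac12,1]$ and $d=3,4,5$. This would call for an off-critical version of the obstacle estimates of \cite{DPR24,RZ}, which exclude long clusters of small capacity.
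\item (Constants, and the subcritical side). We do not show that $\theta(\alpha)/(\alpha-\frac12)$ converges as $\alpha\downarrow\frac12$. Nor do we determine the capacity tail for $\alpha<\frac12$ and $\kappa\gg(\frac12-\alpha)^{-2}$.
\end{enumerate}
\end{remark}

\appendix

\section{Elementary loop estimates}\label{app}

\begin{lemma}\label{lem:app}
\begin{enumerate}[label={(\roman*)}]
\item For $x\in\Z^d$ and $\vartheta\geq1$, the loops through $x$ of size at least $\vartheta$ have $\mu$-mass at most $C/\vartheta$.
\item The loops covering a given segment of length $a\in(0,1]$ in an edge have $\mu$-mass at most $C\log(2/a)$.
\item For $a\in[0,\frac14]$, a soup of intensity at most $\frac34$ on an interval $(0,\delta)$ covers $(a\delta,(1-a)\delta)$ with probability at most $Ca^{1/4}$.
\item For $a\in(0,\frac12]$, a soup of intensity at least $\frac14$ fails to cover the $a$-neighbourhood of a given vertex with probability at most $Ca^{1/8}$.
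\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply the formula in \ref{L2} with $A$ the set of vertices at distance at least $\vartheta/2$ from $x$. One has $g_A(x,x)\geq c$ and $g(x,x)-g_A(x,x)\leq C\vartheta^{2-d}$. For (ii), apply it with $z$ and $A$ the two endpoints of the segment, for which $g_A(z,z)\geq ca$.

For (iii), we may take $\delta=1$ and intensity $\alpha=\frac34$. The ranges $[z,z']$ of the loops form a Poisson process with intensity $\alpha\,dz\,dz'/(z'-z)^2$ \cite{Lup18}. This measure is preserved by $z\mapsto z/(1-z)$, which maps $(0,1)$ onto the half-line. There, the uncovered set is the zero set of a Bessel process of dimension $2\alpha$ \cite{Lup18}. By the generalised arcsine law, $[1,L]$ is covered with probability
\[
\frac{\sin\pi\alpha}{\pi}\int_{L-1}^\infty\frac{u^{\alpha-1}}{1+u}\,du\leq CL^{-1/4},
\]
see also \cite{JLQ}. The claim follows by scaling.

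For (iv), we may take intensity $\frac14$. By \ref{L2}, the local time at the vertex is below $\sqrt a$ with probability at most $Ca^{1/8}$. The excursions reaching distance $a$ along a given edge have mass at least $c/a$. So if the local time is at least $\sqrt a$, the neighbourhood is covered except with probability $2d\exp(-c/\sqrt a)$.
\end{proof}

\end{document}
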